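\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ind}{\mathbb I}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}

\title{Constant-Stretch Correlated Sampling on Matching Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that constant-stretch correlated sampling, recently established for the hypersimplex \citep{ahm2026,cc2026}, is possible on the matching polytope of every graph, at the price of an arbitrarily small uniform loss in the marginals.
Let $G=(V,E)$ be a finite simple graph, let $P(G)$ be the convex hull of its matchings, and let $\eps\in(0,1)$.
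Our main result is a family of random matchings $A(x)$, $x\in P(G)$, generated from one common seed, such that
\[
 \Pp(e\in A(x))=(1-\eps)x_e,\qquad
 \Ex|A(x)\triangle A(y)|\le C(\eps)\|x-y\|_1
\]
for all $e\in E$ and $x,y\in P(G)$.
The constant $C(\eps)=\exp(\poly(1/\eps))$ does not depend on the graph, and the decision on an edge depends only on the input within distance $\poly(1/\eps)$ of it.
For the intersection of two laminar matroids, which covers bipartite $b$-matchings, we obtain stretch $\exp(O(\log^2(1/\eps)))$.
The loss in the marginals is necessary: exact sampling of matchings requires stretch $\Omega(|V|)$.
The restriction to graphs is also necessary: for hypergraphs of bounded rank and degree, the stretch is linear even at constant $\eps$.
As corollaries, we obtain a bicriteria algorithm for multistage matching and a constant-round distributed rounding of fractional matchings in general graphs.
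\end{abstract}

\section{Introduction}

\subsection{Correlated sampling and the matching polytope}

Let $E$ be a finite set.
For $F\subseteq E$ and $x\in\mathbb R^E$, write $\ind_F$ for the indicator vector of $F$ and $x(F)\coloneqq\sum_{e\in F}x_e$.
Let $\mathcal I$ be a family of subsets of $E$ that is closed under taking subsets, and let $P$ be the convex hull of its indicator vectors.
For $\eps\in[0,1)$, an \emph{$\eps$-accurate sampler} is a jointly Borel map $A:P\times\Omega\to\mathcal I$, where $\Omega$ is a probability space of seeds, such that
\begin{equation}\label{eq:accurate}
 \Pp(e\in A(x))=(1-\eps)x_e\qquad\text{for every }x\in P\text{ and }e\in E.
\end{equation}
This is the same as a sampler with exact marginals on $(1-\eps)P$.
It has \emph{stretch} at most $\alpha$ if
\begin{equation}\label{eq:stretch}
 \Ex|A(x)\triangle A(y)|\le\alpha\|x-y\|_1\qquad\text{for every }x,y\in P,
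\end{equation}
where both outputs use the same seed.

Most of what is known concerns a single cardinality constraint, with $\eps=0$.
For choosing one element out of $n$, stretch $2$ goes back to \citet{kt2002}.
For choosing $k$ elements, \citet{chen2017} obtained $O(\log n)$, and \citet{naor2026} obtained $O(\log k)$ and asked for a constant.
\citet{ahm2026} reduced the question to a covariance inequality.
\citet{cc2026} proved that inequality and deduced stretch $6$ on the hypersimplex.
We ask whether constant stretch survives when many constraints overlap.
Matchings are the basic case, as they are in dependent rounding \citep{gkps2006,cvz2011}.

Let $G=(V,E)$ be a finite simple graph.
Write $\delta(v)$ for the set of edges at $v$ and $E[S]$ for the set of edges inside $S\subseteq V$.
By the theorem of \citet{edmonds1965}, the convex hull $P(G)$ of the matchings of $G$ consists of the vectors $x\ge0$ with
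\begin{equation}\label{eq:edmonds}
 x(\delta(v))\le1\quad(v\in V),\qquad
 x(E[S])\le\frac{|S|-1}2\quad(S\subseteq V,\ |S|\text{ odd}).
\end{equation}
We call $x(\delta(v))$ the \emph{load} of $v$.

\subsection{A constant-stretch theorem for every graph}

Our main result is the following.

\begin{theorem}[Matching polytope]\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C(\eps)=\exp(\poly(1/\eps))$ such that the matchings of every finite simple graph admit an $\eps$-accurate sampler with stretch at most $C(\eps)$.

The seed consists of independent variables attached to the vertices and edges, and one shared random integer.
Given that integer, whether $e\in A(x)$ depends only on the input and the seeds within distance $\poly(1/\eps)$ of $e$.
\end{theorem}

The guarantee \eqref{eq:accurate} holds for each edge separately, however small $x_e$ is.
Hence one sampler serves all nonnegative linear objectives at once.

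Marginals $(1-\eps)x$ also appear in the scheme of \citet{cvz2011}, who obtain concentration for a single input.
That scheme starts from a global decomposition of $x$ into matchings and gives no control across inputs.
The maximum-entropy law on matchings has decaying correlations on $(1-\eps)P(G)$ \citep{kk1997}, but its edge weights solve a global system of equations in $x$.
The stable rounding of \citet{ky2023} for bipartite graphs loses a fixed constant factor.
Dynamic rounding algorithms, such as that of \citet{bksw2024}, react to a sequence of updates, and their output may depend on that sequence.
To our knowledge, a graph-independent bound in \eqref{eq:stretch} for small $\eps$ is new even for bipartite graphs.

The proof runs a martingale inside $P(G)$ that keeps nearly tight constraints fixed, in the manner of \citet{gkps2006} and \citet{lm2015}.
It does not try to reach a vertex of the polytope.
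It stops when the support has broken into pieces of bounded diameter, and each piece is then sampled exactly.
Two facts make this work.
First, the nearly tight odd sets form small disjoint blocks, each of which behaves like one vertex; a related laminarity statement is due to \citet{ag2014}.
Second, there is a local random increment whose variance is of order at least $1/\ell$ on an edge in the middle of a path of length $2\ell$, and $O(1/\ell^2)$ on every load.
Long paths therefore disappear before the loads have time to move.
As in \citet{cc2026}, the key estimate is a lower bound on a covariance matrix, although we do not use their inequality.

\subsection{Laminar constraints and sharpness}

A family of subsets of $E$ is \emph{laminar} if any two members are nested or disjoint.
Given two laminar families $\mathcal L_1,\mathcal L_2$ with positive integer capacities $b(S)$, call $I\subseteq E$ \emph{feasible} if $|I\cap S|\le b(S)$ for all $S\in\mathcal L_1\cup\mathcal L_2$.
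This covers bipartite matchings, bipartite $b$-matchings, and hierarchical quotas on both sides of an assignment.
In this setting we obtain a much smaller constant.

\begin{theorem}[Two laminar families]\label{thm:laminar}
For every $\eps\in(0,1/2]$, the feasible sets of any two laminar families admit an $\eps$-accurate sampler with stretch $\exp(O(\log^2(1/\eps)))$.
The bound does not depend on $|E|$, the capacities, or the depth of the families.
\end{theorem}

The proof removes one binary digit at a time by coloring paths and cycles alternately.
This device is standard for bipartite matchings; see \citet{fischer2020} and \citet{bksw2024}.
The new ingredient is a pairing rule whose sensitivity does not grow with the depth.

The next result shows that Theorem~\ref{thm:main} can be extended neither to $\eps=0$ nor to hypergraphs.

\begin{theorem}[Sharpness]\label{thm:lower}
\leavevmode
\begin{enumerate}
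\item[(a)] For every odd $L\ge3$ there is a bipartite graph on $2L$ vertices on which every $\eps$-accurate sampler has stretch at least $(1-2\eps L)(L-1)/2$.
Thus exact samplers need stretch $\Omega(|V|)$, and $C(\eps)\ge1/(32\eps)$ for $\eps\le1/24$.
\item[(b)] There are constants $\eps_0,c>0$ and arbitrarily large hypergraphs of bounded rank and degree on whose matchings every $\eps$-accurate sampler with $\eps\le\eps_0$ has stretch at least $c|E|$.
\end{enumerate}
\end{theorem}

In part (b), the inputs lie in the convex hull of the matchings, so the obstruction is not an integrality gap.
We do not determine the growth of the best constant $C(\eps)$: our upper bounds are far from $1/\eps$.
We also leave open the intersection of two arbitrary matroids.

\subsection{Application: multistage and distributed rounding}

Consider $T$ scenarios on one graph, with rewards $c^1,\ldots,c^T\in\mathbb Q_{\ge0}^E$ and rational weights $w_{st}\ge0$.
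Matchings $M^1,\ldots,M^T$ have \emph{reward} $\sum_tc^t(M^t)$ and \emph{movement} $\sum_{s<t}w_{st}|M^s\triangle M^t|$.
\citet{gtw2014} showed that the multistage problem is hard to approximate within polynomial factors when the matchings must be perfect.
A small loss in reward removes this difficulty.

\begin{corollary}[Multistage matching]\label{cor:multi}
Fix $\eps\in(0,1)$.
Given a budget $\beta\ge0$, let $\mathrm{OPT}$ be the largest reward attainable with movement at most $\beta$.
A randomized polynomial-time algorithm finds matchings with expected reward at least $(1-\eps)\mathrm{OPT}$ and expected movement at most $C(\eps)\beta$.
\end{corollary}

\begin{corollary}[Distributed rounding]\label{cor:local}
In the LOCAL model with one shared random integer, every $x\in P(G)$ can be rounded in $\poly(1/\eps)$ rounds to a matching that contains each edge $e$ with probability exactly $(1-\eps)x_e$.
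The number of rounds does not depend on the size or the maximum degree of $G$.
\end{corollary}

\subsection{Manuscript organization}

Section~\ref{sec:reductions} reduces the problem to inputs whose support has bounded degree.
Section~\ref{sec:blocks} describes the nearly tight odd sets.
Section~\ref{sec:covariance} constructs the random increment and bounds its covariance.
Section~\ref{sec:main} proves Theorem~\ref{thm:main}.
Sections~\ref{sec:laminar} and~\ref{sec:lower} prove Theorems~\ref{thm:laminar} and~\ref{thm:lower}, and Section~\ref{sec:corollaries} proves the corollaries.

\section{Thinning and sparsification}\label{sec:reductions}

It is enough to bound the marginals from below.

\begin{lemma}[Thinning]\label{lem:thin}
Suppose that a jointly Borel map $A':P\times\Omega\to\mathcal I$ satisfies \eqref{eq:stretch}, and that $\pi_e(x)\coloneqq\Pp(e\in A'(x))\ge(1-\eps)x_e$ for all $x$ and $e$.
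Then there is an $\eps$-accurate sampler with stretch at most $2\alpha+1$.
\end{lemma}
\begin{proof}
Put $r_e(x)=(1-\eps)x_e/\pi_e(x)$, with $0/0=0$.
Keep $e\in A'(x)$ when a fresh uniform variable attached to $e$ is less than $r_e(x)$.
This gives \eqref{eq:accurate}.
For two inputs, abbreviate the corresponding values by $\pi,r$ and $\pi',r'$, where $\pi\le\pi'$.
The probability that $e$ belongs to both original outputs and is kept in only one is at most
\[
 \pi|r-r'|\le|\pi r-\pi'r'|+|\pi-\pi'|\le|x_e-y_e|+\Pp\bigl(e\in A'(x)\triangle A'(y)\bigr).
\]
Add the probability that $e\in A'(x)\triangle A'(y)$, and sum over $e$.
\end{proof}

Until the end of Section~\ref{sec:main}, we fix an ordering of $V$ and use the parameters
\begin{equation}\label{eq:parameters}
\begin{gathered}
 q=\lceil7/\eps\rceil\ge8,\qquad \eta=q^{-1},\qquad \kappa=q^{-5},\qquad D=8q^3,\qquad \tau=\eta/D,\qquad \Delta=2qD,\\
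 \ell=(24q^3D)^2,\qquad m=\Delta\ell^2,\qquad h=\Delta\ell,\qquad
 \lambda=(q^7\Delta h)^{-1},\qquad N=\ell^{3/2}\lambda^{-2}.
\end{gathered}
\end{equation}
Each is a fixed power of $q$, up to a constant factor.
For $y\in\mathbb R^E$ and odd $S\subseteq V$, define the \emph{slack}
\[
 \sigma_y(S)\coloneqq\frac{|S|-1}2-y(E[S]).
\]
If $y\ge0$ and all loads are at most $1-\eta$, then $y(E[S])\le(1-\eta)|S|/2$, and so
\begin{equation}\label{eq:large}
 \sigma_y(S)\ge\frac{\eta|S|-1}2.
\end{equation}
In that case, the odd-set constraints with $|S|\ge q$ hold automatically.

Call $y\in P(G)$ \emph{sparse} if its coordinates are multiples of $1/D$ and its loads are at most $1-3\eta$.
The support of a sparse point has maximum degree at most $D$.

\begin{lemma}[Sparsification]\label{lem:sparse}
There is a random map $x\mapsto y^0(x)$ from $P(G)$ to sparse points such that $\Ex y^0_e(x)\ge(1-5\eta)x_e$ and
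\[
 \Ex\,\#\{e:y^0_e(x)\ne y^0_e(x')\}\le3D^2\|x-x'\|_1.
\]
The value $y_e^0$ depends only on the input and the seeds at the edges meeting $e$.
\end{lemma}
\begin{proof}
Put $u=(1-4\eta)x$ and $Y_e=\lfloor Du_e+U_e\rfloor/D$, with independent $U_e$ uniform on $[0,1)$.
Call $v$ overloaded if $Y(\delta(v))>1-3\eta$.
Set $y^0_e=0$ if an endpoint of $e$ is overloaded, and $y^0_e=Y_e$ otherwise.
For odd $S$ with $|S|\le q$, simplicity of $G$ gives
\[
 y^0(E[S])\le\frac{|S|-1}2\left(1-4\eta+\frac{|S|}D\right)\le\frac{|S|-1}2.
\]
Together with \eqref{eq:large}, this shows that $y^0$ is sparse.

If an endpoint $v$ of $e$ is overloaded, then
\[
 \sum_{f\in\delta(v)\setminus\{e\}}(Y_f-u_f)>\eta-\frac1D\ge\frac\eta2.
\]
The sum is independent of $Y_e$, has mean zero, and has variance at most $1/D$.
By Chebyshev's inequality, this event occurs at one of the two endpoints with probability at most $8/(D\eta^2)=\eta$.
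Hence $\Ex y^0_e\ge(1-\eta)u_e\ge(1-5\eta)x_e$.

Finally, change one coordinate of $Y$ by $1/D$.
If the status of an endpoint changes, then at most $D$ other edges at that endpoint are nonzero.
Thus at most $2D+1\le3D$ coordinates of $y^0$ change.
The number of such changes needed to pass from $Y(x)$ to $Y(x')$ has expectation $D\|u-u'\|_1\le D\|x-x'\|_1$.
\end{proof}

\section{Nearly tight odd sets}\label{sec:blocks}

In this section and the next, fix $y\in P(G)$ with all loads at most $1-\eta$.
An odd set $T$ with $|T|\ge3$ is \emph{critical} if $\sigma_y(T)\le\kappa$.
The \emph{blocks} are the parts of the finest partition of $V$ in which every critical set lies inside one part.
A matching $M$ is \emph{tight} on an odd set $T$ if $|M\cap E[T]|=(|T|-1)/2$.

\begin{lemma}[Blocks]\label{lem:blocks}
Every block $S$ has at most $2q$ vertices.
For each $u\in S$, there is a matching $M_u\subseteq E[S]$ in the support of $y$ that covers exactly $S\setminus\{u\}$ and is tight on every critical subset of $S$.
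Every critical set and every block induces a connected subgraph of the support of $y$.
\end{lemma}
\begin{proof}
Let $\mathsf M$ be a random matching with marginals $y$.
For odd $T$, the slack of $\ind_{\mathsf M}$ on $T$ is a nonnegative integer with mean $\sigma_y(T)$.
Therefore
\begin{equation}\label{eq:two-events}
 \Pp(\mathsf M\text{ is not tight on }T)\le\sigma_y(T),\qquad
 \Pp(\mathsf M\text{ does not cover }u)\ge\eta.
\end{equation}

\medskip\noindent\emph{Step 1: unions.}
Let $U,T$ be odd sets with a common vertex $u$ and $\sigma_y(U)+\sigma_y(T)<\eta$.
By \eqref{eq:two-events}, some matching misses $u$ and is tight on both sets.
It matches $U\setminus\{u\}$ within itself and $T\setminus\{u\}$ within itself.
Hence it matches $(U\cup T)\setminus\{u\}$ within itself.
It follows that $U\cup T$ is odd, and so is $U\cap T$.
The function $S\mapsto y(E[S])$ is supermodular and $\sigma_y(U\cap T)\ge0$, so
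\begin{equation}\label{eq:union}
 \sigma_y(U\cup T)\le\sigma_y(U)+\sigma_y(T).
\end{equation}

\medskip\noindent\emph{Step 2: the size of a block.}
The lemma is trivial for singleton blocks, with $M_u=\varnothing$.
Any other block $S$ is the last term of a chain $U_1\subsetneq U_2\subsetneq\cdots$, where $U_1$ is critical and $U_{i+1}$ is the union of $U_i$ with a critical set that meets it.
We claim that $U_i$ is odd, $\sigma_y(U_i)\le i\kappa$, and $i\le|U_i|\le2q$.
By \eqref{eq:large}, an odd set with slack at most $1/2$ has at most $2q$ vertices.
This gives the claim for $i=1$.
Since $(2q+1)\kappa<\eta$, it also gives the induction step, by \eqref{eq:union}.
Thus $S$ is odd, $|S|\le2q$, and $\sigma_y(S)\le2q\kappa$.

\medskip\noindent\emph{Step 3: the matchings.}
Consider the affine functions $w\mapsto\sigma_w(T)$ on $\mathbb R^{E[S]}$, where $T=S$ or $T$ is a critical subset of $S$.
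Their span has dimension at most $|E[S]|+1\le2q^2$.
Choose a basis among them.
By \eqref{eq:two-events}, the probability that some basis function is nonzero at $\mathsf M$ is at most $2q^2\cdot2q\kappa<\eta$.
So, with positive probability, $\mathsf M$ misses $u$ and all these functions vanish.
Take $M_u=\mathsf M\cap E[S]$ for such an outcome.

If $T$ is critical and $u\in T$, then $M_u$ contains a perfect matching of $T\setminus\{u\}$.
If the support induced on $T$ were disconnected, it would have an odd component, and a vertex $u\in T$ outside that component would give a contradiction.
A block is a connected union of critical sets, so it is connected too.
\end{proof}

From now on, $M_u$ is the lexicographically first admissible matching, and the \emph{root} $r(u)$ is the first vertex of the block of $u$.
By Lemma~\ref{lem:blocks}, the block of $u$, its root, and $M_u$ are determined by $y$ within distance $4q$ of $u$ in the support.

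\section{A covariance bound}\label{sec:covariance}

Assume in addition that the support of $y$ has maximum degree at most $D$.
The \emph{block graph} $\Gamma$ is the multigraph whose vertices are the blocks and whose edges are the support edges joining distinct blocks.
Its maximum degree is at most $\Delta$.
An edge of $\Gamma$ is \emph{deep} if it is the middle edge of a path through $2\ell$ distinct blocks.

Let $B$ be the unsigned vertex-edge incidence matrix of $\Gamma$.
Its column sums are $2$ and its row sums are at most $\Delta$, so $0\preceq B^\top B\preceq2\Delta I$.
Put
\[
 Q\coloneqq I-\frac{B^\top B}{2\Delta},\qquad
 \Sigma\coloneqq\frac1m\sum_{j=0}^{m-1}Q^{2j}\preceq I.
\]

\begin{lemma}[Covariance bound]\label{lem:cov}
We have
\begin{equation}\label{eq:cov}
 \Sigma\succeq(I+\ell^2B^\top B)^{-1},\qquad
 B\Sigma B^\top\preceq\frac2{\ell^2}I.
\end{equation}
Moreover, $\Sigma_{ee}\ge1/(3\ell)$ for every deep edge $e$.
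\end{lemma}
\begin{proof}
An eigenvalue $\theta\in[0,1]$ of $B^\top B/(2\Delta)$ corresponds to the eigenvalue
\[
 \phi(\theta)=\frac1m\sum_{j=0}^{m-1}(1-\theta)^{2j}
\]
of $\Sigma$.
Summing a geometric series gives $\theta\phi(\theta)\le1/m$.
Hence $\|B\Sigma^{1/2}\|^2\le2\Delta/m=2/\ell^2$, which is the second inequality.
For $\theta>0$, put $\gamma=1-(1-\theta)^2\le2\theta$.
Since $(1-\gamma)^m\le1/(1+m\gamma)$,
\[
 \phi(\theta)=\frac{1-(1-\gamma)^m}{m\gamma}\ge\frac1{1+m\gamma}\ge\frac1{1+2m\theta}.
\]
The bound also holds at $\theta=0$.
As $m/\Delta=\ell^2$, this is the first inequality.

By that inequality and Cauchy--Schwarz, every nonzero vector $w$ satisfies
\[
 \Sigma_{ee}\ge\frac{w_e^2}{\|w\|_2^2+\ell^2\|Bw\|_2^2}.
\]
Let $(f_i)_{|i|<\ell}$ be the edges of a path witnessing that $e=f_0$ is deep.
Take $w_{f_i}=(-1)^i(1-|i|/\ell)$, and $w=0$ elsewhere.
Then $w_e=1$ and $\|w\|_2^2\le\ell$.
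The vector $Bw$ equals $\pm1/\ell$ at each of the $2\ell$ blocks of the path and vanishes elsewhere.
The denominator is therefore at most $\ell+2\ell$.
\end{proof}

We now turn this covariance into an increment on the original graph.

\begin{lemma}[Increment]\label{lem:increment}
There is a random vector $Z\in\mathbb R^E$, supported on the support of $y$, with the following properties.
\begin{enumerate}
\item[(i)] $\Ex Z=0$, and $|Z_e|\le\Delta h$ and $|Z(\delta(v))|\le\Delta h$ for all $e$ and $v$.
\item[(ii)] $Z(E[T])=0$ for every critical set $T$.
\item[(iii)] $\Ex Z(\delta(v))^2\le10/\ell^2$ for every vertex $v$.
\item[(iv)] $\Ex Z_e^2\ge1/(4\ell)$ for every deep edge $e$.
\end{enumerate}
The value $Z_e$ is determined by $y$ and by independent signs on the edges, within distance $O(qm)$ of $e$ in the support.
\end{lemma}
\begin{proof}
Let $g^0,\ldots,g^{m-1}$ be independent vectors of independent fair signs on the edges of $\Gamma$.
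Set
\[
 \zeta=\frac1{\sqrt m}\sum_{j=0}^{m-1}Q^jg^j,\qquad
 z_e=\zeta_e\,\ind\{|\zeta_e|\le h\}.
\]
Then $\operatorname{Cov}(\zeta)=\Sigma$, and $\Ex z=0$ by symmetry.
Each $\zeta_e$ is a weighted sum of independent signs with variance at most one.
Hence $\Ex\zeta_e^4\le3$, and
\[
 \Ex\zeta_e^2-\Ex z_e^2=\Ex(\zeta_e-z_e)^2\le\frac3{h^2}.
\]
Lemma~\ref{lem:cov} now gives, for every block $S$ and every deep edge $e$,
\begin{equation}\label{eq:clipped}
 \Ex(Bz)_S^2\le2\cdot\frac2{\ell^2}+2\Delta^2\cdot\frac3{h^2}=\frac{10}{\ell^2},\qquad
 \Ex z_e^2\ge\frac1{3\ell}-\frac3{h^2}\ge\frac1{4\ell}.
\end{equation}
Define
\[
 Z\coloneqq\sum_{e=uv\in E(\Gamma)}z_e\Bigl(\ind_{\{e\}}+\ind_{M_u}-\ind_{M_{r(u)}}+\ind_{M_v}-\ind_{M_{r(v)}}\Bigr).
\]
The vector $\ind_{M_u}-\ind_{M_{r(u)}}$ moves one unit of load from $u$ to $r(u)$.
So the vector in parentheses puts load one on each of $r(u)$ and $r(v)$, and load zero elsewhere.
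Consequently $Z(\delta(v))=(Bz)_S$ if $v$ is the root of $S$, and $Z(\delta(v))=0$ if $v$ is not a root.
Also $Z_e=z_e$ on the edges of $\Gamma$.
With \eqref{eq:clipped}, this proves (iii) and (iv).

An edge inside a block receives at most $\Delta$ contributions, each of size at most $h$.
The same is true of $(Bz)_S$, which proves (i).
A critical set $T$ contains no edge of $\Gamma$, and all the matchings $M_u$ of its block have the same number of edges in $E[T]$.
This proves (ii).
Finally, $Q^j$ only connects edges at distance at most $j$ in $\Gamma$, and each block is connected and has at most $2q$ vertices.
\end{proof}

\section{Rounding on general graphs}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe how to round a fixed sparse point $y^0$.
For $t=0,\ldots,N-1$, let $Z^t$ be the increment of Lemma~\ref{lem:increment} at $y^t$, drawn with fresh signs, and put
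\[
 \widetilde y^{\,t}=y^t+\lambda Z^t.
\]
Say that a vertex \emph{fails} at this step if its load under $\widetilde y^{\,t}$ exceeds $1-2\eta$.
Obtain $y^{t+1}$ from $\widetilde y^{\,t}$ by setting to zero all coordinates smaller than $\tau$ and all edges at failing vertices.

Let $\mathsf t$ be uniform on $\{0,\ldots,N-1\}$ and independent of everything else; this is the shared integer.
Obtain $y^*$ from $y^{\mathsf t}$ by setting its deep edges to zero.
For each connected component of the support of $y^*$, decompose the restriction of $y^*$ into matchings by a fixed rule.
Sample one of them with a uniform variable attached to the first vertex of the component.
The output $R(y^0)$ is the union of these matchings.

\medskip\noindent\emph{Step 1: feasibility.}
We show by induction that $y^t\in P(G)$, that its loads are at most $1-2\eta$, that its nonzero coordinates are at least $\tau$, and that its support lies in that of $y^0$.
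This holds for $t=0$.
Since
\[
 \lambda\Delta h=q^{-7}\le\tau\le\eta,
\]
property (i) shows that $\widetilde y^{\,t}\ge0$ and that its loads are at most $1-\eta$.
By \eqref{eq:large}, only odd sets $S$ with $3\le|S|<q$ remain to be checked.
If $S$ is critical, its slack is unchanged by (ii).
Otherwise its slack exceeds $\kappa$ and changes by at most $q^2\lambda\Delta h=\kappa$.
Thus $\widetilde y^{\,t}\in P(G)$.
Setting coordinates to zero preserves membership in $P(G)$ and restores the other conditions.
In particular $y^*\in P(G)$, so the decompositions exist and $R(y^0)$ is a matching.

\medskip\noindent\emph{Step 2: marginals.}
Fix $e$ with $y^0_e>0$, and consider the martingale
\[
 W^t=y^0_e+\lambda\sum_{s<t}Z^s_e.
\]
It equals $y^t_e$ until $e$ is set to zero.
Afterwards it stays at the value that $e$ had just before being set to zero.
So $W^t\in[0,1]$, and orthogonality of the increments gives $\lambda^2\sum_{t<N}\Ex(Z^t_e)^2\le1$.
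By (iv),
\begin{equation}\label{eq:deep}
 \Pp(e\text{ is deep in }y^{\mathsf t})\le\frac{4\ell}{N\lambda^2}=\frac4{\sqrt\ell}.
\end{equation}
The load of $v$ under $\widetilde y^{\,t}$ is at most $1-3\eta+\lambda\sum_{s\le t}Z^s(\delta(v))$.
By (iii) and Doob's maximal inequality,
\begin{equation}\label{eq:fail}
 \Pp(v\text{ fails at some step})\le\frac{10N\lambda^2}{\ell^2\eta^2}=\frac{10q^2}{\sqrt\ell}.
\end{equation}
If $e$ is not deep at time $\mathsf t$ and neither endpoint ever fails, then $W^{\mathsf t}-y^*_e\le\tau$.
In every case, $W^{\mathsf t}-y^*_e\le1$.
Since $\Ex W^{\mathsf t}=y^0_e\ge1/D$, equations \eqref{eq:deep} and \eqref{eq:fail} yield
\begin{equation}\label{eq:marginal}
 \Pp(e\in R(y^0))=\Ex y^*_e\ge y^0_e-\tau-\frac{24q^2}{\sqrt\ell}=y^0_e-\frac{2\eta}D\ge(1-2\eta)y^0_e.
\end{equation}

\medskip\noindent\emph{Step 3: locality.}
Once the deep edges are removed, the block graph of $y^{\mathsf t}$ has no path through $2\ell$ blocks, since the middle edge of such a path is deep.
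Each block remains connected and has at most $2q$ vertices.
Hence every component of the support of $y^*$ has diameter at most $4q\ell$.

Each of the $N$ steps has radius $O(qm)$ in the current support, and the supports only shrink.
Recognizing deep edges and sampling the components takes radius $O(q\ell)$.
So there is $\rho=O(Nqm)=\poly(1/\eps)$ with the following property.
For a fixed seed, whether $e\in R(y^0)$ is determined by the values of $y^0$ on the edges having an endpoint within distance $\rho$ of $e$ in the support of $y^0$.

\medskip\noindent\emph{Step 4: stretch.}
Let two sparse points differ on a set $F$ of edges, and round them with the same seed.
An edge belonging to exactly one output lies in the support of one of the points.
By Step 3, it is within distance $\rho$, in that support, of an endpoint of an edge of $F$.
Both supports have maximum degree at most $D$.
The outputs therefore differ in at most $8D^{\rho+1}|F|$ edges.

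Put $A'(x)=R(y^0(x))$, using independent seeds for the two stages.
By Lemma~\ref{lem:sparse}, $A'$ satisfies \eqref{eq:stretch} with $\alpha=24D^{\rho+3}$.
By that lemma and \eqref{eq:marginal},
\[
 \Pp(e\in A'(x))\ge(1-2\eta)(1-5\eta)x_e\ge(1-\eps)x_e.
\]
The map $A'$ is jointly Borel, because $y^0$ is Borel and takes finitely many values.
Lemma~\ref{lem:thin} gives the theorem with $C(\eps)=48D^{\rho+3}+1$.
Thinning preserves locality, since $\pi_e(x)$ depends only on $x$ within distance $\rho+O(1)$ of $e$.
\end{proof}

\section{Two laminar families}\label{sec:laminar}

We may assume that both families contain every singleton, with capacity one.
For an integer $K\ge1$, let
\[
 \mathcal N_K\coloneqq\{n\in\mathbb Z_{\ge0}^E:n(S)\le Kb(S)\text{ for all }S\in\mathcal L_1\cup\mathcal L_2\}.
\]
The elements of $\mathcal N_1$ are the indicator vectors of the feasible sets.

\begin{lemma}[Halving]\label{lem:halve}
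For every $p\in(0,1/2)$, there is a random map $H$ from $\mathbb Z_{\ge0}^E$ to itself that sends $\mathcal N_{2K}$ into $\mathcal N_K$ for every $K$, and satisfies
\[
 \Ex H(n)_e\ge(1-2p)\frac{n_e}2,\qquad
 \Ex\|H(n)-H(n')\|_1\le\frac{69}{p^2}\|n-n'\|_1.
\]
\end{lemma}
\begin{proof}
The seed marks each element red with probability $p$, marks it blue with probability $p$, and gives it a fair sign, all independently.
Represent each family by a rooted binary tree with leaf set $E$, in such a way that each member of the family is the set of leaves below some node.
Let $O=\{e:n_e\text{ is odd}\}$.
A node is \emph{branching} if each of its two subtrees contains a red element of $O$.

In each tree, pair elements from the leaves upward.
A leaf passes itself to its parent if it is in $O$ and is not red.
A node that receives two elements pairs them and passes nothing.
A node that receives one element passes it on, unless the node is branching, in which case the element is left unpaired.

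The two pairings form paths and even cycles on the non-red elements of $O$.
Delete the blue elements.
In each remaining component, give the first element its own sign and alternate the signs from there.
Give sign $-1$ to the red and blue elements of $O$.
Denoting the resulting signs by $\xi_e$, with $\xi_e=0$ outside $O$, set $H(n)=(n+\xi)/2$.
For $e\in O$, we have $\Ex\xi_e\ge-2p\ge-2pn_e$, which proves the first inequality.

\medskip\noindent\emph{Feasibility.}
Let $S$ belong to one of the families and contain $k$ red elements of $O$.
The pairs formed in the subtree of $S$ contribute at most zero to $\xi(S)$, and the red elements contribute $-k$.
The subtree has at most $\max\{k-1,0\}$ branching nodes, each leaving at most one element unpaired.
At most one further element is passed out of the subtree.
Hence $\xi(S)\le1$.
For $n\in\mathcal N_{2K}$, this gives $2H(n)(S)\le2Kb(S)+1$, and integrality gives $H(n)(S)\le Kb(S)$.

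\medskip\noindent\emph{Sensitivity.}
By the triangle inequality, we may assume that $n$ and $n'$ differ by one in a single coordinate $e$.
In either tree, only the ancestors of $e$ can behave differently in the two runs.
List, from the bottom, those ancestors whose subtree not containing $e$ meets $O$; the other ancestors form no pairs.
Each listed subtree contains a red element of $O$ with probability at least $p$, independently.
At the second ancestor where this happens, the node is branching in both runs and passes nothing.
Above it, the two runs agree.
The expected number of listed ancestors up to this point, or up to the root if there is no such point, is at most $2/p$.
Each forms at most one pair in each run.
Over both trees, the expected number of pairs present in only one run is thus at most $8/p$.

These pairs do not depend on the blue marks.
A component containing neither $e$ nor an element of such a pair occurs in both runs and receives the same signs.
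Given the red marks, the component of any fixed element has expected size at most $2/p$ in each run.
Every coordinate of $H$ changes by at most one.
The expected distance is therefore at most $1+2(1+16/p)(2/p)\le69/p^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laminar}]
In this proof, put $\eta=\eps/4$, and let $K=2^J$ be the smallest power of two with $K\ge32/\eta^3$.
Set $n_e=\lfloor(1-\eta)Kx_e+U_e\rfloor$, with independent uniform $U_e$.

For $i=1,2$, scan $E$ in a fixed order, giving each $e$ the largest value $n^i_e\le n_e$ that respects the capacities $Kb$ of $\mathcal L_i$.
This is the greedy algorithm on a laminar matroid of unit copies.
Adding one element to a matroid changes its greedy basis by at most one insertion and one deletion.
So $n\mapsto n^i$ is $2$-Lipschitz in $\ell_1$.
The coordinatewise minimum $\bar n$ of $n^1$ and $n^2$ belongs to $\mathcal N_K$, and
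\[
 \Ex\|\bar n(x)-\bar n(x')\|_1\le4K\|x-x'\|_1.
\]

If $n^i_e<n_e$, then $n(S)>Kb(S)$ for some $S\in\mathcal L_i$ containing $e$.
For that set,
\[
 \sum_{f\in S\setminus\{e\}}(n_f-\Ex n_f)>\eta Kb(S)-1\ge\frac{\eta Kb(S)}2.
\]
These sums are independent of $n_e$ and have variance at most $Kb(S)$.
The members of $\mathcal L_i$ containing $e$ form a chain.
Apply Kolmogorov's inequality to those with $2^a\le b(S)<2^{a+1}$.
The probability that one of them satisfies the displayed inequality is at most $8\cdot2^{-a}/(\eta^2K)$.
Summing over $a\ge0$ and over both families gives at most $32/(\eta^2K)\le\eta$.
Hence $\Ex\bar n_e\ge(1-\eta)^2Kx_e$.

Now apply $J$ independent copies of the map in Lemma~\ref{lem:halve}, with $p=\eta/J$.
The result is a feasible set.
It contains $e$ with probability at least $(1-2p)^J(1-\eta)^2x_e\ge(1-\eps)x_e$.
Since $J=O(\log(1/\eps))$, it satisfies \eqref{eq:stretch} with
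\[
 \alpha=4K\left(\frac{69J^2}{\eta^2}\right)^J=\exp\bigl(O(\log^2(1/\eps))\bigr).
\]
Lemma~\ref{lem:thin} completes the proof.
\end{proof}

\section{Sharpness}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Take two disjoint paths $a_1\cdots a_L$ and $b_1\cdots b_L$.
Adding the edges $a_1b_1$ and $a_Lb_L$ gives one cycle, and adding $a_1b_L$ and $a_Lb_1$ instead gives another.
Their union is bipartite because $L$ is odd.
Let $x$ and $y$ equal $1/2$ on the respective cycles and zero elsewhere, so that $\|x-y\|_1=2$.

A perfect matching of either cycle uses exactly one of its two added edges.
Within each path, it is determined by the endpoint that this edge covers.
An added edge of the first cycle and one of the second have different endpoints on one of the paths.
The corresponding perfect matchings then differ on all $L-1$ edges of that path.

The matching $A(x)$ lies in the first cycle almost surely and has expected size $(1-\eps)L$.
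It is therefore perfect with probability at least $1-\eps L$, and the same holds for $A(y)$.
Thus
\[
 \Ex|A(x)\triangle A(y)|\ge(1-2\eps L)(L-1).
\]
For the bound on $C(\eps)$, take the largest odd $L\le1/(4\eps)$.
Then $L-1\ge1/(8\eps)$ whenever $\eps\le1/24$.
\end{proof}

For part (b), we use two standard facts.
First, there are constants $d,d',\gamma>0$ and, for infinitely many $n$, matrices $H\in\mathbb F_2^{M\times n}$ with $M\le n/2$, at most $d$ ones per column, and between one and $d'$ ones per row, such that
\begin{equation}\label{eq:expander}
 |Hu|\ge|u|\qquad\text{whenever }|u|\le\gamma n.
\end{equation}
Here $|\cdot|$ is the Hamming weight.
These are the parity-check matrices of expander codes \citep{ss1996}.
Second, at least $|K|\log_2(2^n/|K|)$ edges of the hypercube leave any nonempty set $K\subseteq\mathbb F_2^n$ \citep{harper1964}.
The argument is of the overlap-gap type surveyed by \citet{gamarnik2021}.

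\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $E$ consist of the pairs $(j,s)$, where $j$ is a row of $H$ and $s$ is an assignment of bits to the variables in that row.
Two distinct elements conflict if they disagree on a common variable.
Represent an element by the hyperedge consisting of a private vertex and one vertex for each conflict in which it takes part.
This hypergraph has bounded rank and degree, its matchings are the conflict-free sets, and $|E|=O(n)$.

Each $a\in\mathbb F_2^n$ defines a matching $I(a)$, made of its restrictions to the $M$ rows.
Let $x(a)$ be the average of $\ind_{I(a+c)}$ over $c\in\ker H$.
Then $x(a+c)=x(a)$ for $c\in\ker H$.
Also $\|x(a)-x(a')\|_1\le2d$ when $a$ and $a'$ are adjacent in the hypercube.

Consider an $\eps$-accurate sampler with stretch $\alpha$ and $\eps\le\gamma/20$, and write $A_a=A(x(a))$.
Let $\widehat a$ be the assignment specified by $A_a$, with unassigned variables set to zero, and put $u_a=\widehat a+a$.
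Almost surely $A_a$ lies in the support of $x(a)$, so $Hu_a$ vanishes on every row represented in $A_a$.
Call $a$ \emph{good} if at most $\gamma n/4$ rows are not represented.
The expected number of such rows is $\eps M$.
By Markov's inequality, $a$ is good with probability at least $9/10$.

Fix the seed.
For good $a,a'$, we have $|H(u_a+u_{a'})|\le\gamma n/2$.
By \eqref{eq:expander}, the weight $|u_a+u_{a'}|$ is either at most $\gamma n/2$ or greater than $\gamma n$.
The first alternative is therefore an equivalence relation on good points.
For nonzero $c\in\ker H$, we have $u_{a+c}=u_a+c$ and $|c|>\gamma n$.
Each class thus meets each coset of $\ker H$ at most once, and has at most $2^{n/2}$ points.
By the isoperimetric inequality, at least $n/2$ edges per point leave each class.

Now choose a uniform point $a$, a uniform neighbor $a'$, and a random seed.
The probability that both points are good and inequivalent is at least
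\[
 \frac12\cdot\frac9{10}-\frac1{10}\ge\frac13.
\]
On this event, $|\widehat a+\widehat{a'}|\ge\gamma n-1$.
Every variable on which the two assignments differ is set to one by an element of $A_a\triangle A_{a'}$.
Hence $|\widehat a+\widehat{a'}|\le d'|A_a\triangle A_{a'}|$.
Taking expectations gives $2d\alpha\ge(\gamma n-1)/(3d')$.
\end{proof}

\section{Corollaries}\label{sec:corollaries}

\subsection{Multistage matching}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Maximize $\sum_t\langle c^t,x^t\rangle$ over $x^1,\ldots,x^T\in P(G)$, subject to
\[
 \sum_{s<t}w_{st}\|x^s-x^t\|_1\le\beta.
\]
This linear program has value at least $\mathrm{OPT}$.
It is solvable in polynomial time, because the constraints \eqref{eq:edmonds} can be separated in polynomial time \citep{pr1982}.

Output $M^t=A'(x^t)$, with one seed for all scenarios, where $A'$ is the sampler of Section~\ref{sec:main} before thinning.
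Both guarantees follow by linearity of expectation.
After sparsification, $A'$ performs a bounded number of bounded-radius computations on a graph of bounded degree.
All numbers involved are rational, since $m$ is a perfect square.
For fixed $\eps$, the running time is therefore polynomial.
\end{proof}

\subsection{Distributed rounding}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Order the vertices by their identifiers.
In $\poly(1/\eps)$ rounds, the endpoints of each edge collect the input and the seeds within the radius given by Theorem~\ref{thm:main}.
Together with the shared integer, these determine whether the edge belongs to $A(x)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Ahn and Guha(2014)]{ag2014}
K.~J. Ahn and S.~Guha.
Near linear time approximation schemes for uncapacitated and capacitated $b$-matching problems in nonbipartite graphs.
In \emph{SODA}, 2014.

\bibitem[Anari et~al.(2026)]{ahm2026}
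N.~Anari, A.~Haqi, and E.~Ma.
On rounding on the hypersimplex.
arXiv:2606.00996, 2026.

\bibitem[Bhattacharya et~al.(2024)]{bksw2024}
S.~Bhattacharya, P.~Kiss, A.~Sidford, and D.~Wajc.
Near-optimal dynamic rounding of fractional matchings in bipartite graphs.
In \emph{STOC}, 2024.

\bibitem[Cesari and Colomboni(2026)]{cc2026}
T.~Cesari and R.~Colomboni.
Sharp normalized covariance bounds and constant-stretch correlated sampling on the hypersimplex.
arXiv:2607.13990, 2026.

\bibitem[Chekuri et~al.(2011)]{cvz2011}
C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen.
Multi-budgeted matchings and matroid intersection via dependent rounding.
In \emph{SODA}, 2011.

\bibitem[Chen et~al.(2017)]{chen2017}
S.~Chen, D.~Di~Castro, Z.~Karnin, L.~Lewin-Eytan, J.~Naor, and R.~Schwartz.
Correlated rounding of multiple uniform matroids and multi-label classification.
In \emph{ICALP}, 2017.

\bibitem[Edmonds(1965)]{edmonds1965}
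J.~Edmonds.
Maximum matching and a polyhedron with $0,1$-vertices.
\emph{J. Res. Nat. Bur. Standards}, 69B:125--130, 1965.

\bibitem[Fischer(2020)]{fischer2020}
M.~Fischer.
Improved deterministic distributed matching via rounding.
\emph{Distributed Computing}, 33:279--291, 2020.

\bibitem[Gamarnik(2021)]{gamarnik2021}
D.~Gamarnik.
The overlap gap property: a topological barrier to optimizing over random structures.
\emph{Proc. Natl. Acad. Sci. USA}, 118(41), 2021.

\bibitem[Gandhi et~al.(2006)]{gkps2006}
R.~Gandhi, S.~Khuller, S.~Parthasarathy, and A.~Srinivasan.
Dependent rounding and its applications to approximation algorithms.
\emph{J. ACM}, 53(3):324--360, 2006.

\bibitem[Gupta et~al.(2014)]{gtw2014}
A.~Gupta, K.~Talwar, and U.~Wieder.
Changing bases: multistage optimization for matroids and matchings.
In \emph{ICALP}, 2014.

\bibitem[Harper(1964)]{harper1964}
L.~H. Harper.
Optimal assignments of numbers to vertices.
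\emph{J. Soc. Indust. Appl. Math.}, 12:131--135, 1964.

\bibitem[Kahn and Kayll(1997)]{kk1997}
J.~Kahn and P.~M. Kayll.
On the stochastic independence properties of hard-core distributions.
\emph{Combinatorica}, 17:369--391, 1997.

\bibitem[Kleinberg and Tardos(2002)]{kt2002}
J.~Kleinberg and \'E.~Tardos.
Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields.
\emph{J. ACM}, 49(5):616--639, 2002.

\bibitem[Kumabe and Yoshida(2023)]{ky2023}
S.~Kumabe and Y.~Yoshida.
Lipschitz continuous algorithms for graph problems.
In \emph{FOCS}, 2023.

\bibitem[Lovett and Meka(2015)]{lm2015}
S.~Lovett and R.~Meka.
Constructive discrepancy minimization by walking on the edges.
\emph{SIAM J. Comput.}, 44(5):1573--1582, 2015.

\bibitem[Naor et~al.(2026)]{naor2026}
J.~Naor, N.~Raju, A.~Shetty, A.~Srinivasan, R.~Valieva, and D.~Wajc.
Dimension-free correlated sampling for the hypersimplex.
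In \emph{ITCS}, 2026. arXiv:2511.13573.

\bibitem[Padberg and Rao(1982)]{pr1982}
M.~W. Padberg and M.~R. Rao.
Odd minimum cut-sets and $b$-matchings.
\emph{Math. Oper. Res.}, 7(1):67--80, 1982.

\bibitem[Sipser and Spielman(1996)]{ss1996}
M.~Sipser and D.~A. Spielman.
Expander codes.
\emph{IEEE Trans. Inform. Theory}, 42(6):1710--1722, 1996.

\end{thebibliography}
\end{document}
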